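# Optimal transport and the high-friction limit for finite-energy compressible flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that finite-energy weak solutions of the Euler–Poisson system converge to solutions of the Keller–Segel system in the high-friction limit. The result holds in every dimension, for large, ill-prepared data with vacuum, and assumes no regularity of the limit. For bounded limits we obtain a rate in the Wasserstein distance, which is the optimal $O(\varepsilon)$ when the initial dissipation is finite. On $\mathbb R^d$ we show that weak solutions of the damped Euler equations converge in $L^1$ to the Barenblatt solution at the optimal rate $t^{-1/(d(\gamma-1)+2)}$. The results also cover measure-valued solutions with small defect, which we construct for all finite-energy data. The main tool is a second-order evolution variational inequality that is valid for weak solutions.

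## 1. Introduction

Let $\gamma>1$, $b\in\mathbb R$ and $0<\varepsilon\le1$. On the unit torus consider the Euler–Poisson system with friction,

$$\partial_t\rho+\operatorname{div}J=0,\qquad \varepsilon^2\Big(\partial_tJ+\operatorname{div}\frac{J\otimes J}{\rho}\Big)+J+\nabla\rho^\gamma=b\rho\nabla\Phi_\rho, \tag{1.1}$$

where $-\Delta\Phi_\rho=\rho-1$. This is the system of [1] without capillarity, written in terms of $J=\rho u/\varepsilon$. Its formal limit as $\varepsilon\to0$ is the Keller–Segel equation

$$\partial_t\sigma=\Delta\sigma^\gamma-b\operatorname{div}(\sigma\nabla\Phi_\sigma). \tag{1.2}$$

**Previous results on the limit.** Lattanzio and Tzavaras [2] justified the limit for weak solutions by the relative energy method. Gallenmüller, Gwiazda, Świerczewska-Gwiazda and Woźnicki [1] extended this to dissipative measure-valued solutions. Both results need a smooth solution of (1.2) bounded away from vacuum, well-prepared data, and a smallness condition on $b>0$. The main theorem of [1] also needs $\gamma\ge2$.

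Compensated compactness gives results in one dimension [3], and in several dimensions under a priori assumptions on the solutions [4]. Ill-prepared data have been treated for smooth solutions without vacuum; see [5] for recent large-data results. Carrillo, Choi and Tse [6] introduced a Wasserstein approach. In several dimensions it assumes Lipschitz velocities and convexity conditions on the potentials.

**Previous results on large times.** On $\mathbb R^d$, with $b=0$ and $\varepsilon=1$, solutions of finite mass are expected to approach the Barenblatt solution (Liu [7]). For bounded entropy solutions in one dimension this was proved by Huang, Marcati and Pan [8]. Huang, Pan and Wang [9] obtained the $L^1$ rate $t^{-1/(4(\gamma+1))+}$ for $1<\gamma<3$, and Geng–Huang and Luo–Xiao extended and improved it [10]. Small smooth perturbations of the Barenblatt solution are treated in [11]. To my knowledge, convergence was not known for general weak solutions in dimension $d\ge2$, and the optimal rate was not known for weak solutions in any dimension.

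**What is new.**

- Theorems 1 and 2 establish the limit (1.1) → (1.2) without smoothness, positivity, well-preparedness or smallness of $b$.
- Theorem 3 proves the Barenblatt asymptotics, with the optimal rate, for all $d\ge1$ and $\gamma>1$.
- Theorem 4 provides solutions to which these theorems apply, for all finite-energy data.
- Proposition 8 shows that the direct analogue of Theorem 1 fails with capillarity, and gives the correct statement in one dimension. The multidimensional capillary problem is not resolved here.

## 2. Results

Let $\Omega=\mathbb T^d$, or let $\Omega=\mathbb R^d$ and $b=0$. The mass is normalized to one by scaling. Densities on $\mathbb R^d$ are assumed to have finite second moment. Write $W$ for the quadratic Wasserstein distance, and put

$$\theta=d(\gamma-1),\qquad \ell=\gamma+\frac1d,\qquad \mathcal U(\rho)=\int\frac{\rho^\gamma}{\gamma-1},\qquad V(t)^2=\int\frac{|J_t|^2}{\rho_t}.$$

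**Definition.** Let $0\le\varepsilon\le1$. A *solution with force $f$* on $[0,T]$ consists of a weakly continuous curve of probability densities $\rho_t$, a flux $J$, and a measurable family $R_t$ of positive semidefinite matrix-valued measures, such that

$$\partial_t\rho+\operatorname{div}J=0,\qquad \varepsilon^2\partial_tJ+J+\operatorname{div}\Big(\varepsilon^2\frac{J\otimes J}\rho+\rho^\gamma I+R\Big)=f \tag{2.1}$$

in distributions. We require that $f\in L^1((0,T)\times\Omega)$, that $f=0$ a.e. on $\{\rho=0\}$, and that for some $A<\infty$

$$\operatorname*{ess\,sup}_{t\le T}\Big(\int\rho_t^\gamma+\varepsilon^2V^2\Big)+\int_0^T(V^2+r)\,dt\le A,\qquad r(t):=\operatorname{tr}R_t(\Omega). \tag{2.2}$$

It is a *solution of (1.1)* if $f=b\rho\nabla\Phi_\rho$, and a *weak solution* if in addition $R=0$. Weak solutions of (1.2) are the case $\varepsilon=0$, $R=0$.

The Reynolds stress $R$ records the oscillations and concentrations of a measure-valued solution [12]. The energy is

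$$E=\frac{\varepsilon^2}2V^2+\mathcal U(\rho)-\frac b2\int|\nabla\Phi_\rho|^2 .$$

A solution of (1.1) defined for all $t\geq 0$ is *dissipative* if $J$ is weakly continuous and there is a right-continuous function $\mathcal E$ such that

$$\mathcal E(t)+\int_0^tV^2\ \text{ is nonincreasing},\qquad D:=\mathcal E-E\ge0,\qquad r\le\max(2,\theta)\,D\ \text{ a.e.}$$

Weak solutions satisfying the energy inequality $E'\le -V^2$ are dissipative, with $D=0$ a.e.

We use two hypotheses:

$$\text{(H1)}\quad b=0\ \text{ or }\ \gamma>2-\tfrac3{d+1};\qquad\qquad \text{(H2)}\quad b\le0\ \text{ or }\ \gamma>2-\tfrac2d .$$

Condition (H1) is no restriction for $d\le2$, and it reads $\gamma>5/4$ for $d=3$. Condition (H2) is the usual subcriticality condition, and it serves only to make the energy coercive. Indeed, if $\gamma>2-\frac2d$ and $p$ is slightly above $\max(1,\frac{2d}{d+2})$, then

$$\int|\nabla\Phi_\rho|^2\le C\|\rho\|_p^2\le C\|\rho\|_\gamma^{2\gamma'/p'},\qquad 2\gamma'/p'<\gamma .$$

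So under (H2) every dissipative solution satisfies (2.2), with $A$ depending only on $\mathcal E(0),T,d,\gamma,b$.

**Theorem 1 (high-friction limit).** *Assume (H1). Let $(\rho^\varepsilon,J^\varepsilon,R^\varepsilon)$, $\varepsilon\to0$, be solutions of (1.1) on $[0,T]\times\mathbb T^d$ satisfying (2.2) with a common $A$. Suppose that they are weak solutions or, more generally, that $\int_0^Tr^\varepsilon\to0$. Then there is a weak solution $\sigma$ of (1.2) such that, along a subsequence,*

$$\sup_{t\le T}W(\rho^\varepsilon_t,\sigma_t)\to0,\qquad \rho^\varepsilon\to\sigma\ \text{ in }L^p((0,T)\times\mathbb T^d)\ \text{ for }1\le p<\gamma+\tfrac1d,$$

*and $J^\varepsilon\rightharpoonup-\nabla\sigma^\gamma+b\sigma\nabla\Phi_\sigma$.*

**Theorem 2 (rate).** *Assume (H1). Let $\sigma$ be a bounded weak solution of (1.2) on $[0,T']\times\mathbb T^d$, and let $T<T'$. Every solution of (1.1) satisfying (2.2) obeys*

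$$\sup_{t\le T}W(\rho_t,\sigma_t)\le C\Big(W(\rho_0,\sigma_0)+\varepsilon^{2/3}+\Big(\int_0^Tr\Big)^{1/2}\Big),$$

*with $C=C(d,\gamma,b,A,T,T',\sigma)$. If $\int|\nabla\sigma_0^\gamma|^2/\sigma_0<\infty$, then $\varepsilon^{2/3}$ can be replaced by $\varepsilon$. The rate $\varepsilon$ is optimal.*

For the next result put

$$\beta=\frac1{\theta+2},\qquad B(y)=\Big(\tfrac{\gamma-1}\gamma\big(C_*-\tfrac12|y|^2\big)\Big)_+^{1/(\gamma-1)},\qquad B_a(x)=a^{-d}B(x/a),$$

where $C_*$ is fixed by $\int B=1$. The Barenblatt solution of $\partial_t\sigma=\Delta\sigma^\gamma$ is $B_{a(t)}$, with $a(t)=(t/\beta)^\beta$.

**Theorem 3 (Barenblatt asymptotics).** *Let $\Omega=\mathbb R^d$, $\varepsilon=1$, $b=0$. Consider a dissipative solution with $\int_0^\infty D<\infty$, for instance any weak solution satisfying the energy inequality. Then for $t\ge1$,*

$$\|\rho_t-B_{a(t)}\|_{L^1}\le C\,t^{-\frac1{d(\gamma-1)+2}},\qquad W(\rho_t,B_{a(t)})\le C,$$

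$$\int_t^\infty\!\!\int\rho\,\Big|\frac J\rho-\frac{\beta x}s\Big|^2dx\,ds\le \frac Ct .$$

*The first two estimates are optimal.*

**Theorem 4 (existence).** *Assume (H1) and (H2), and let $\varepsilon\in(0,1]$ and $\delta>0$. For all data with $\rho_0\in L^\gamma(\Omega)$ and $\int|J_0|^2/\rho_0<\infty$, there is a global dissipative solution with $D(0)=0$ and $D(t)\le\delta e^{-t}$.*

With $\delta=\varepsilon^2$, Theorem 4 supplies solutions covered by Theorems 1–3 for every family of data of bounded energy.

Some smallness of $R$ is necessary in Theorem 1. For $b=0$, any smooth density $\bar\rho$ is a steady solution for every $\varepsilon$, with $J=0$ and $R=(\max\bar\rho^\gamma-\bar\rho^\gamma)I$.

## 3. A second-order variational inequality for weak solutions

We use the following standard facts [13, 14, 15].

**(T1)** The optimal map from a density $\rho$ to a density $\sigma$ is the $\rho$-a.e. unique map $\nabla\psi$, with $\psi$ convex, that pushes $\rho$ to $\sigma$. On the torus, $\psi-|x|^2/2$ is required to be periodic. The optimal map from $\sigma$ to $\rho$ is the inverse map. The displacement $z=x-\nabla\psi$ satisfies $W^2=\int\rho|z|^2$, and $|z|\le\sqrt d$ on the torus. On $\mathbb R^d$, if $\sigma$ is supported in $\{|y|\le L\}$, we may take $|\nabla\psi|\le L$.

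**(T2)** The Hessian $D^2\psi$ is a positive semidefinite measure. Its absolutely continuous part $\nabla^2\psi$ satisfies $\rho=\sigma(\nabla\psi)\det\nabla^2\psi$ at $\rho$-a.e. point.

**(T3)** The continuity equation implies $W(\rho_s,\rho_t)\le\int_s^tV$.

**(T4)** On the torus, if $\rho^n\rightharpoonup\rho$ and $\sigma^n\rightharpoonup\sigma$ in $L^\gamma$, then $z^n\to z$ in measure on $\{\rho>0\}$.

To see (T4), note that the normalized potentials are locally uniformly Lipschitz. Along subsequences they converge, and their gradients converge a.e. Each limit gradient pushes $\rho$ to $\sigma$, so (T1) identifies it. This stability also gives the measurability in time needed below.

For $M\in(0,\infty)$ put

$$\Lambda_M(\rho)=c_0M^{-1/d}\int_{\{\rho>2M\}}\rho^\ell,$$

and put $\Lambda_\infty=0$. The constant $c_0=c_0(d,\gamma)>0$ is fixed in the next proof.

**Lemma 5.** *Let $(\rho,J,R)$ be a solution with force $f$. Let $\sigma\in L^\gamma$ be a fixed probability density with $\sigma\le M\le\infty$.*

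*(a) On $\mathbb T^d$, let $w(t)=\frac12W^2(\rho_t,\sigma)$, and let $z_t$ be the displacement from $\rho_t$ to $\sigma$. Then in $\mathcal D'(0,T)$,*

$$\varepsilon^2w''+w'+\mathcal U(\rho_t)-\mathcal U(\sigma)+\Lambda_M(\rho_t)\le\varepsilon^2V^2+r+\int f_t\cdot z_t. \tag{3.1}$$

*(b) On $\mathbb R^d$, let $f=0$ and let $\sigma$ have compact support. Let $\Gamma(t)$ be the maximum of $\int x\cdot y\,d\pi$ over couplings $\pi$ of $\rho_t$ and $\sigma$. Then in $\mathcal D'(0,T)$,*

$$\varepsilon^2\Gamma''+\Gamma'\ge(\theta+1)\,\mathcal U(\rho_t)-\mathcal U(\sigma). \tag{3.2}$$

For $\varepsilon=0$, (3.1) refines the evolution variational inequality of [13]. The second variation along a smooth flow (Step 2 below) appears in [6]. Pairing a positive tensor with the Hessian of a transport potential (Step 3) is the idea behind Serre's compensated integrability [16]. These two ideas combine for weak solutions because every error created by mollification has a favourable sign.

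*Proof.* **Step 1: mollification.** Let a subscript $\eta$ denote convolution in space and time at scale $\eta$. The time kernel is smooth, nonnegative and compactly supported. The space kernel is $\omega=c\exp(-\sqrt{1+|x|^2})$. We work on a compact subinterval of $(0,T)$. There $\rho_\eta>0$, and $\rho_\eta$ and $v=J_\eta/\rho_\eta$ are smooth. Put

$$\Pi=\varepsilon^2\frac{J\otimes J}\rho+\rho^\gamma I+R,\qquad P=\Pi_\eta-\varepsilon^2\rho_\eta v\otimes v,\qquad \dot v=\partial_tv+v\cdot\nabla v .$$

The functions $(J\cdot\xi)^2/\rho$ and $\rho^\gamma$ are convex in $(\rho,J)$. Hence Jensen's inequality and (2.1) give

$$P\ge\rho_\eta^\gamma I,\qquad \partial_t\rho_\eta+\operatorname{div}(\rho_\eta v)=0,\qquad \rho_\eta(\varepsilon^2\dot v+v)=f_\eta-\operatorname{div}P. \tag{3.3}$$

Let $w^\eta$, $\Gamma^\eta$, $\psi$ and $z^\eta$ refer to the transport from $\rho_\eta(t)$ to $\sigma$. Let $X_h$ be the flow of $v$ from time $t$ to time $t+h$.

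**Step 2: second variation.** On the torus, lift the flow to $\mathbb R^d$. Then

$$w^\eta(t+h)\le\phi(h):=\frac12\int|X_h-\nabla\psi|^2\rho_\eta(t),$$

with equality at $h=0$. Since $\phi''$ is bounded uniformly in $t$, the function $w^\eta$ is semiconcave. So the singular part of $(w^\eta)''$ is nonpositive, and for a.e. $t$,

$$(w^\eta)'=\phi'(0)=\int\rho_\eta\, z^\eta\cdot v,\qquad (w^\eta)''\le\phi''(0)=\int\rho_\eta\big(|v|^2+z^\eta\cdot\dot v\big).$$

Insert (3.3) and integrate by parts, using $Dz^\eta=I-D^2\psi$. This gives, in distributions,

$$\varepsilon^2(w^\eta)''+(w^\eta)'\le\int\operatorname{tr}\Pi_\eta+\int f_\eta\cdot z^\eta-\int P:D^2\psi. \tag{3.4}$$

On $\mathbb R^d$ we use $|\nabla\omega|\le\omega$ and $(|J|_\eta)^2\le\rho_\eta\,(|J|^2/\rho)_\eta$. These show that $J_\eta$ and

$$\rho_\eta\dot v=\partial_tJ_\eta+\operatorname{div}(J_\eta\otimes J_\eta/\rho_\eta)$$

are bounded, uniformly in $t$, by an integrable function of $x$. Since $v$ is smooth and $\rho_\eta v$ is integrable, the flow exists for a.e. starting point and transports $\rho_\eta$ [13, Proposition 8.1.8].

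The maps $h\mapsto v(t+h,X_h)$ and $h\mapsto\dot v(t+h,X_h)$ are continuous into $L^1(\rho_\eta(t))$, because they are pointwise continuous and their norms are continuous. Hence $h\mapsto\int X_h\cdot\nabla\psi\,\rho_\eta(t)$ is $C^2$, with uniformly bounded second derivative. It touches $\Gamma^\eta(t+h)$ from below at $h=0$. As before we obtain

$$\varepsilon^2(\Gamma^\eta)''+(\Gamma^\eta)'\ge-\int\nabla\psi\cdot\operatorname{div}P=\int P:D^2\psi. \tag{3.5}$$

Cutoffs justify the last equality, since $\nabla\psi$ is bounded, $P$ and $\operatorname{div}P$ are integrable, and $P:D^2\psi\ge0$.

**Step 3: the pressure.** Let $j=(\det\nabla^2\psi)^{1/d}=(\rho_\eta/\sigma(\nabla\psi))^{1/d}$, and let

$$g(j)=j^{-\theta}-1+\theta(j-1)\ge0 .$$

We have $\int\rho_\eta^\gamma j^{-\theta}=\int\rho_\eta\,\sigma(\nabla\psi)^{\gamma-1}=\int\sigma^\gamma$. By (3.3), (T2) and the arithmetic–geometric mean inequality,

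$$\int P:D^2\psi\ge d\int\rho_\eta^\gamma j=(\theta+1)\,\mathcal U(\rho_\eta)-\mathcal U(\sigma)+\int\frac{\rho_\eta^\gamma\, g(j)}{\gamma-1}. \tag{3.6}$$

Choose $c_0$ so that $g(j)\ge c_0(\gamma-1)j$ for $j\ge2^{1/d}$. Since $j\ge(\rho_\eta/M)^{1/d}$, the last term in (3.6) is at least $\Lambda_M(\rho_\eta)$.

**Step 4: the limit $\eta\to0$.** We have $W(\rho_\eta(t),\rho_t)\to0$ uniformly in $t$, so $w^\eta\to w$. By gluing couplings, $\Gamma$ is $W$-Lipschitz in $\rho$, with constant $(\int|y|^2\sigma)^{1/2}$. So $\Gamma^\eta\to\Gamma$ as well.

Next, $\rho_\eta\to\rho$ in $L^\gamma_{t,x}$, and $\int\operatorname{tr}\Pi_\eta\to\varepsilon^2V^2+\theta\,\mathcal U(\rho)+r$ in $L^1_t$. Fatou's lemma handles $\Lambda_M$. The force term converges by (T4), because $f_\eta\to f$ in $L^1$, $z^\eta$ is bounded, and $f$ vanishes on $\{\rho=0\}$. Thus (3.4)–(3.6) yield (3.1) and (3.2). ∎

## 4. Proof of Theorem 1

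Let $G$ be the Green function of the torus, so that $|\nabla G(x)|\le C|x|^{1-d}$. When $b=0$, all force estimates in Sections 4, 5 and 7 are simply omitted. When $b\ne0$, (H1) lets us fix $q\in(\frac{2d}{d+1},2)$ such that

$$\lambda:=\frac{(2-\ell)q}{2-q}<\gamma .$$

Indeed, at $q=\frac{2d}{d+1}$ this quantity equals $2d-1-d\gamma$, which is less than $\gamma$ by (H1). Then $\nabla G\in L^{q'/2}$, and Young's inequality gives

$$\|\nabla G*u\|_{q'}\le\|\nabla G\|_{q'/2}\|u\|_q,\qquad \|\nabla G*u\|_\infty\le C\|u\|_\infty. \tag{4.1}$$

For $K\ge2$ write $\rho^\flat=\rho1_{\{\rho\le K\}}$ and $\rho^\sharp=\rho1_{\{\rho>K\}}$. If $\int\rho^\gamma\le A$, Hölder's inequality gives, with $\kappa=(\gamma-\lambda)(2-q)/q>0$,

$$\|\rho^\sharp\|_q^2\le\Big(\int_{\{\rho>K\}}\rho^\lambda\Big)^{\frac{2-q}q}\int(\rho^\sharp)^\ell\le CK^{-\kappa}\int(\rho^\sharp)^\ell. \tag{4.2}$$

**Lemma 6.** *Assume (H1). Solutions of (1.1) on the torus satisfying (2.2) obey $\int_0^T\!\int\rho^\ell\le C$, uniformly in $\varepsilon$. Consequently, for $b\neq0$,*

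$$\int_0^T\|\rho\|_q^2\le C,\qquad \int_0^T\|\rho^\sharp\|_q^2\le CK^{-\kappa}. \tag{4.3}$$

*The same bounds hold if $G$ is replaced by a mollification of $G$.*

*Proof.* Integrate (3.1) in time, with $\sigma\equiv1$. The boundary terms are bounded, since $w\le d$ and $\varepsilon^2|w'|\le\varepsilon^2\sqrt d\,V\le C$. Hence $\iint\rho^\ell\le C+C\|f\|_{L^1}<\infty$. By (4.1) and (4.2),

$$\|f\|_{L^1}\le C\int_0^T\|\rho\|_q^2\le CK^2+CK^{-\kappa}\iint\rho^\ell .$$

For large $K$ the last term can be absorbed. Then (4.2) gives (4.3). ∎

The force is weakly continuous under these bounds. Suppose that $\rho^n_t\rightharpoonup\rho_t$ for each $t$, that $\rho^n$ is bounded in $L^2_tL^q_x$, and that $\nabla G^n\to\nabla G$ in $L^{q'/2}$. Then

$$\rho^n\,\nabla G^n*\rho^n\to\rho\,\nabla G*\rho\quad\text{in }\mathcal D'. \tag{4.4}$$

This is clear for a fixed smooth kernel. By (4.1), the kernels can be replaced by a smooth one with uniformly small error.

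Fix $\zeta\in C_c^\infty(0,1)$ with $\int\zeta^2=1$. For $h>0$ put $\chi(\tau)=h^{-1}\zeta(\tau/h)^2$.

*Proof of Theorem 1.* By (T3) and the Arzelà–Ascoli theorem, a subsequence converges in $W$, uniformly in time, to a curve $\sigma$. It satisfies $\int\sigma_t^\gamma\le A$ and

$$W^2(\sigma_{s+\tau},\sigma_s)\le A\tau,\qquad \int_0^{T-\tau}W^2(\sigma_{s+\tau},\sigma_s)\,ds\le A\tau^2. \tag{4.5}$$

For $s\in(0,T-h)$, apply (3.1) to $\rho^\varepsilon$ with target $\sigma_s$, and test with $\chi(t-s)$. By (4.1),

$$\Big|\int f\cdot z\Big|\le CK\,W(\rho_t^\varepsilon,\sigma_s)+C\|\rho^\varepsilon_t\|_q\,\|(\rho^\varepsilon_t)^\sharp\|_q .$$

Integrate in $s$ and let $\varepsilon\to0$. The terms containing $\varepsilon^2$ or $r^\varepsilon$ vanish. Using (4.3) and (4.5), we get

$$\limsup_{\varepsilon\to0}\int_h^{T-h}\mathcal U(\rho^\varepsilon_t)\,dt\le\int_0^T\mathcal U(\sigma_s)\,ds+A\int|\chi'(\tau)|\tau^2d\tau+CK\sqrt h+CK^{-\kappa/2}.$$

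The second term on the right is $O(h)$. So is the contribution of the two time intervals omitted on the left. Let $h\to0$ and then $K\to\infty$ to obtain

$$\limsup_{\varepsilon\to0}\|\rho^\varepsilon\|_{L^\gamma_{t,x}}\le\|\sigma\|_{L^\gamma_{t,x}} .$$

By uniform convexity, $\rho^\varepsilon\to\sigma$ strongly in $L^\gamma$. By Lemma 6, the convergence holds in $L^p$ for all $p<\ell$.

By (2.2), $J^\varepsilon$ is bounded in $L^2_tL_x^{2\gamma/(\gamma+1)}$. Any weak limit $\bar J$ satisfies $\iint|\bar J|^2/\sigma\le A$, by convexity. Passing to the limit in (2.1) with the help of (4.4) gives $\partial_t\sigma+\operatorname{div}\bar J=0$ and $\bar J=-\nabla\sigma^\gamma+b\sigma\nabla\Phi_\sigma$. ∎

## 5. Proof of Theorem 2

Loeper's estimate for the Poisson force [17] requires both densities to be bounded, and $\rho$ need not be. We use the term $\Lambda_M$ in (3.1) to control the large values of $\rho$.

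**Lemma 7.** *Assume (H1). Let $\int\rho^\gamma\le A$ and $\sigma\le M<\infty$. Let $\nabla\psi=x-z$ be the optimal map from $\rho$ to $\sigma$. Then, with $C=C(d,\gamma,b,A,M)$,*

$$\Big|b\int\rho\,z\cdot\big(\nabla\Phi_\rho-\nabla\Phi_\sigma\circ\nabla\psi\big)\Big|\le C\big(1+\|\nabla^2\Phi_\sigma\|_\infty\big)W^2(\rho,\sigma)+\Lambda_M(\rho).$$

*Proof.* We may assume that the right side is finite. Replacing $\nabla\Phi_\sigma\circ\nabla\psi$ by $\nabla\Phi_\sigma$ changes the integral by at most $\|\nabla^2\Phi_\sigma\|_\infty W^2$.

Let $K\ge2M$. Let $\sigma^\flat$ and $\sigma^\sharp$ be the images of $\rho^\flat$ and $\rho^\sharp$ under $\nabla\psi$; both are bounded by $M$. Then $\nabla\Phi_\rho-\nabla\Phi_\sigma=F^\flat+F^\sharp$, where

$$F^\flat=\nabla G*(\rho^\flat-\sigma^\flat),\qquad F^\sharp=\nabla G*(\rho^\sharp-\sigma^\sharp).$$

For $\tau\in[0,1]$, the image of $\rho^\flat$ under $x-\tau z$ has density at most $K$. This follows from (T2) and the inequality $\det((1-\tau)I+\tau\nabla^2\psi)\ge(\det\nabla^2\psi)^\tau$. Therefore, as in [17],

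$$\|F^\flat\|_2^2=\int_0^1\!\!\int\rho^\flat\,z\cdot F^\flat(x-\tau z)\,dx\,d\tau\le\sqrt K\,W\,\|F^\flat\|_2 .$$

Also $\|F^\flat\|_\infty\le CK$. Since $\|\sigma^\sharp\|_q^q\le K^{q-1}\int\rho^\sharp\le\|\rho^\sharp\|_q^q$, we have $\|F^\sharp\|_2\le\|F^\sharp\|_{q'}\le C\|\rho^\sharp\|_q$. Hence

$$\begin{aligned}
\int\rho^\flat|z||F^\flat+F^\sharp|&\le\sqrt K\,W\big(\sqrt K\,W+C\|\rho^\sharp\|_q\big)\le2KW^2+C\|\rho^\sharp\|_q^2,\\
\int\rho^\sharp|z||F^\flat|&\le CK\int\rho^\sharp|z|\le CK^2W^2+\int\rho^\sharp,\\
\int\rho^\sharp|z||F^\sharp|&\le C\|\rho^\sharp\|_q^2 .
\end{aligned}$$

By (4.2), the sum is at most $CK^2W^2+C(K^{-\kappa}+K^{1-\ell})\int(\rho^\sharp)^\ell$. Choose $K$ so large that $C|b|(K^{-\kappa}+K^{1-\ell})\le c_0M^{-1/d}$. ∎

*Proof of Theorem 2.* **Step 1: the limit potential.** We use the following theorem of Hwang and Zhang [18, Theorem A]. Let $u\in C_tL^1_x$ be a bounded nonnegative solution of $u_t=\Delta u^\gamma+\operatorname{div}(uF)$ in the unit parabolic cylinder, with $u^\gamma\in L^2_tH^1_x$ and $F$ bounded. Then $u$ is Hölder continuous in the half cylinder, with constants depending only on $d$, $\gamma$ and the bounds on $u$ and $F$.

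Since $\sigma$ is bounded, $\nabla\Phi_\sigma$ is bounded and the flux lies in $L^2$. So $\sigma^\gamma\in L^2_tH^1_x$ and $\partial_t\sigma\in L^2_tH^{-1}_x$. The chain rule for convex functionals on $H^{-1}$ shows that $\int\sigma_t^{\gamma+1}$ is continuous, and hence $\sigma\in C_tL^1_x$.

Apply the theorem to $(\tau,y)\mapsto\sigma(s+s\tau,x_0+\sqrt s\,y)$. This gives $\|\sigma_s\|_{C^\nu}\le Cs^{-\nu/2}$ for some $\nu\in(0,1)$. Schauder's estimate then gives

$$\|\nabla^2\Phi_{\sigma_s}\|_\infty\le Cs^{-1/2},\qquad 0<s\le T'. \tag{5.1}$$

**Step 2: doubling the time variable.** We follow the scheme of Kruzhkov and Kuznetsov for conservation laws. Put $w(t,s)=\frac12W^2(\rho_t,\sigma_s)$.

Apply (3.1) to $\rho$, with target $\sigma_s$ and $M=\|\sigma\|_\infty$. Apply it also to $\sigma$, with $\varepsilon=0$, target $\rho_t$ and $M=\infty$. Add the two inequalities. The internal energies cancel. By (T1), the force terms add up to the expression in Lemma 7. Together with (5.1), this gives

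$$\varepsilon^2\partial_t^2w+\partial_tw+\partial_sw\le\varepsilon^2V(t)^2+r(t)+Cs^{-1/2}w \tag{5.2}$$

in distributions on $(0,T)\times(0,T')$.

For $0<h\le T'-T$ define

$$Y(t)=\int\chi(s-t)\,w(t,s)\,ds,\qquad Q(t)=\int\chi(s-t)\,\partial_tw(t,s)\,ds .$$

Since $s>t$ on the support of $\chi(s-t)$, (5.2) gives

$$(Y+\varepsilon^2Q)'\le\varepsilon^2V^2+r+Ct^{-1/2}Y-\varepsilon^2\int\chi'(s-t)\,\partial_tw\,ds .$$

By (T3), $|\partial_tw|\le V\sqrt{2w}$. The Cauchy–Schwarz inequality therefore gives

$$\varepsilon^2|Q|\le\tfrac12Y+\varepsilon^4V^2\le\tfrac12Y+A\varepsilon^2,$$

$$\varepsilon^2\Big|\int\chi'(s-t)\,\partial_tw\,ds\Big|\le\frac{C\varepsilon^2}hV\sqrt Y\le Y+\frac{C\varepsilon^4}{h^2}V^2 .$$

So $Z=Y+\varepsilon^2Q+A\varepsilon^2$ satisfies $\frac12Y\le Z\le\frac32Y+2A\varepsilon^2$, and

$$Z'\le Ct^{-1/2}Z+(\varepsilon^2+C\varepsilon^4h^{-2})V^2+r .$$

Let $\operatorname{osc}(h)=\sup_{|s-s'|\le h}W(\sigma_s,\sigma_{s'})$. Then $|\sqrt{2Y(t)}-W(\rho_t,\sigma_t)|\le\operatorname{osc}(h)$. Gronwall's lemma yields

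$$\sup_{t\le T}W(\rho_t,\sigma_t)\le C\Big(W(\rho_0,\sigma_0)+\varepsilon+\frac{\varepsilon^2}h+\operatorname{osc}(h)+\Big(\int_0^Tr\Big)^{1/2}\Big). \tag{5.3}$$

Here $C$ is independent of $h$, of $\varepsilon\in[0,1]$, and of $T<T'$.

**Step 3: choice of $h$.** By (T3), $\operatorname{osc}(h)\le C\sqrt h$. The choice $h=(T'-T)\varepsilon^{4/3}$ gives the rate $\varepsilon^{2/3}$.

Now suppose that $\int|\nabla\sigma_0^\gamma|^2/\sigma_0<\infty$. The constant curve $\sigma_0$ is a solution with force $\nabla\sigma_0^\gamma$. So (3.1) gives

$$\mathcal U(\sigma_0)-\mathcal U(\sigma_s)\le CW(\sigma_0,\sigma_s).$$

Applying (3.1) to $\sigma$ with target $\sigma_0$, we deduce $\frac d{ds}W^2(\sigma_s,\sigma_0)\le CW(\sigma_s,\sigma_0)$. Hence $W(\sigma_\tau,\sigma_0)\le C\tau$.

Next apply (5.3) with $\varepsilon=0$ to $\rho_t=\sigma_{t+\tau}$ on $[0,T'-\tau]$, and let $h\to0$. This gives $W(\sigma_{t+\tau},\sigma_t)\le C\tau$, so $\operatorname{osc}(h)\le Ch$. The choice $h=(T'-T)\varepsilon$ now gives the rate $\varepsilon$.

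**Step 4: optimality.** Let $\xi(t)=\varepsilon(1-e^{-t/\varepsilon^2})\,n$, where $n$ is a unit vector. Then $\varepsilon^2\xi''+\xi'=0$. So if $(\rho,J,R)$ solves (1.1), then $(\rho,J+\rho\xi',R)(t,x-\xi(t))$ does too. The new solution has the same initial density and the same $r$, and it satisfies (2.2) uniformly in $\varepsilon$.

Suppose that $\sigma_T$ is not constant. Testing with a Fourier mode shows that $W(\sigma_T,\sigma_T(\cdot-\xi(T)))\ge c\varepsilon$ for a suitable $n$ and small $\varepsilon$. So the two solutions cannot both be $o(\varepsilon)$-close to $\sigma$. ∎

## 6. Proof of Theorem 3

**Step 1: two static inequalities.** For a probability density $n$ put

$$\mathcal H(n)=\mathcal U(n)-\mathcal U(B)+\frac12\int|y|^2(n-B).$$

Then

$$\tfrac12W^2(n,B)\le\mathcal H(n),\qquad \|n-B\|_1^2\le C\,\mathcal H(n). \tag{6.1}$$

The first is the Talagrand-type inequality that follows from the $1$-displacement convexity of $\mathcal H$ [19, 13].

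For the second, let $U(s)=s^\gamma/(\gamma-1)$. We have $U'(B)+|y|^2/2\ge C_*$, with equality on $\{B>0\}$. Hence

$$\mathcal H(n)\ge\int\big(U(n)-U(B)-U'(B)(n-B)\big)\ge c\int_{\{B>0\}}B^{\gamma-2}(B-n)_+^2 .$$

Moreover $\|n-B\|_1=2\int(B-n)_+$, and $\int_{\{B>0\}}B^{2-\gamma}<\infty$ because $\frac{2-\gamma}{\gamma-1}>-1$. The Cauchy–Schwarz inequality completes the proof of (6.1).

**Step 2: notation.** Write $a=a(t)$ and

$$\alpha=\frac{a'}a=a^{-\theta-2}=\frac\beta t,\qquad\text{so that}\qquad \alpha'=-(\theta+2)\alpha^2 .$$

Since $\beta<\frac12$, the function $(a')^2$ is integrable at infinity.

Let $m(t)=\frac12\int|x|^2\rho_t$ and $m_B=\frac12\int|y|^2B$. Let $\Gamma(t)$ be as in Lemma 5(b), with target $B$. Put

$$w=\tfrac12W^2(\rho_t,B_a)=m-a\Gamma+a^2m_B,$$

$$H=\mathcal U(\rho_t)+\alpha m-a^{-\theta}\big(\mathcal U(B)+m_B\big).$$

With $n_t=a^d\rho_t(a\,\cdot)$ we have $H=a^{-\theta}\mathcal H(n_t)$. So (6.1) gives $H\ge\alpha w$.

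Testing (2.1) with cutoffs of $|x|^2/2$ and of $x$ gives the virial identity

$$m'=\int x\cdot J,\qquad m''+m'=V^2+\theta\,\mathcal U(\rho_t)+r. \tag{6.2}$$

For each constant $a>0$, Lemma 5(b) with target $B_a$ gives

$$a(\Gamma''+\Gamma')\ge(\theta+1)\,\mathcal U(\rho_t)-a^{-\theta}\mathcal U(B). \tag{6.3}$$

Thus $\Gamma''+\Gamma'$ is a measure with nonnegative singular part. For a.e. $t$, its density satisfies (6.3) for all rational $a>0$, and hence for all $a>0$. So (6.3) also holds with $a=a(t)$.

**Step 3: the Wasserstein bound.** Put $p=m'-a\Gamma'$. This is the derivative of $\frac12W^2(\rho_t,B_a)$ with $a$ held fixed. By (T3),

$$|p|\le V\sqrt{2w}\le\tfrac12w+V^2,\qquad |\Gamma'|\le V\sqrt{2m_B}.$$

From (6.2) and (6.3),

$$\begin{aligned}
(w+p)'&=(m''+m')-a(\Gamma''+\Gamma')+\alpha(w-m+a^2m_B)-a'\Gamma'\\
&\le V^2+r-(H-\alpha w)+Ca'V .
\end{aligned}$$

The energy inequality bounds $\sup V$ and $\int_0^\infty V^2$. By hypothesis, $r$ is integrable. Hence $V^2+r+Ca'V$ is integrable on $(\frac14,\infty)$. Integrating from a suitable time in $(\frac14,\frac12)$ gives

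$$\sup_{t\ge1/2}w(t)+\int_{1/2}^\infty(H-\alpha w)\,dt\le C .$$

This proves the Wasserstein estimate. It also gives

$$m\le Ca^2\quad(t\geq\tfrac12),\qquad \int_{t/2}^tH\le C\quad(t\ge1). \tag{6.4}$$

**Step 4: decay at every time.** Let

$$k=\frac12\int\rho\Big|\frac J\rho-\alpha x\Big|^2=\frac12V^2-\alpha m'+\alpha^2m .$$

Then $k\le V^2+2\alpha^2m\le V^2+C(a')^2$, so $k$ is integrable on $(\frac12,\infty)$. Consider the nonnegative function

$$N=k+D+H=\mathcal E-\alpha m'+(\alpha^2+\alpha)m-a^{-\theta}\big(\mathcal U(B)+m_B\big).$$

Using $\mathcal E'\le-V^2$, (6.2) and the formula for $\alpha'$, we find

$$N'\le-2k-\theta\alpha H-\alpha r-\alpha V^2+(\theta+3)\alpha^2m'-2(\theta+2)\alpha^3m .$$

Since $|m'|\le V\sqrt{2m}$, Young's inequality and (6.4) give

$$N'+2k\le C\alpha^3m\le Ct^{-2}. \tag{6.5}$$

By (6.4) and the integrability of $k$ and $D$, we have $\int_{t/2}^tN\le C$. Hence, for a.e. $t\ge1$,

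$$N(t)\le\frac2t\int_{t/2}^tN+\frac Ct\le\frac Ct .$$

It follows that $\mathcal H(n_t)=a^\theta H\le Ca^{-2}$. By lower semicontinuity this holds for every $t\ge1$. Now (6.1) gives

$$\|\rho_t-B_a\|_1=\|n_t-B\|_1\le C/a\le Ct^{-\beta}.$$

Integrating (6.5) over $(t,\infty)$ gives the velocity estimate.

**Step 5: optimality.** The translate of a solution by $\xi\ne0$ is again a solution. We have $W(B_a,B_a(\cdot-\xi))=|\xi|$, and $\|B_a-B_a(\cdot-\xi)\|_1\ge c/a$ for large $a$. So a solution and its translate cannot both satisfy a better estimate. ∎

## 7. Proof of Theorem 4

The compactness argument follows [12]. For the Euler system without forces, solutions with arbitrarily small defect were found by Feireisl, Jüngel and Lukáčová-Medviďová [20]. Step 3 is a variant of their idea.

**Step 1: approximation.** On a torus, replace $G$ by the smooth kernel $G^n=e^{\Delta/n}G$. The interaction energy becomes $-\frac b2\int\rho\,G^n*\rho$.

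Approximate the data by a smooth positive density and a velocity in the space $\mathcal P_N$ of trigonometric polynomials of degree at most $N$, in such a way that the energies converge. This can be done by mollifying $(\rho_0,J_0)$ and then projecting the velocity.

We seek $v(t)\in\mathcal P_N$, with $\rho$ solving the continuity equation for $J=\rho v$, such that the momentum equation holds against test functions in $\mathcal P_N$. The method of characteristics and a contraction argument give a local solution. Testing with $v$ gives $E'=-V^2$.

By weak compactness, $\int\rho|v|^2\ge c_N\|v\|_2^2$ for $v\in\mathcal P_N$, uniformly over probability densities bounded in $L^\gamma$. Here we use that a nonzero trigonometric polynomial vanishes only on a null set. So $v$ stays bounded, and the solution is global.

**Step 2: limits.** We first let $N\to\infty$. If $b\ne0$, we then let $n\to\infty$. If $\Omega=\mathbb R^d$, we instead restrict the data to tori of side $L$ and let $L\to\infty$. The same argument handles each of these limits.

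The forces are equi-integrable in time, with values in $L^1$. For $n\to\infty$ this follows from Lemma 6. So $\rho_t$ and $J_t$ converge weakly for every $t$, along a subsequence. The functions $\mathcal E$ converge pointwise by Helly's theorem. The forces converge by (4.4). The interaction energies converge because (H1) implies $\gamma>\frac{2d}{d+2}$ when $b\ne0$, so that $L^\gamma$ embeds compactly in $H^{-1}$.

By convexity, the weak-$*$ limits of $J\otimes J/\rho$ and $\rho^\gamma$ exceed the corresponding functions of the limit by measures $R_1\ge0$ and $R_2\ge0$. Let $R_3\ge0$ be the limit of the Reynolds stresses. Then (2.1) holds with $R=\varepsilon^2R_1+R_2I+R_3$, and for a.e. $t$,

$$D\ge\frac{\varepsilon^2}2\operatorname{tr}R_1(\Omega)+\frac{R_2(\Omega)}{\gamma-1}+\frac{\operatorname{tr}R_3(\Omega)}{\max(2,\theta)}\ge\frac r{\max(2,\theta)} .$$

Lower semicontinuity preserves the monotonicity of $\mathcal E+\int_0^tV^2$ and the inequality $D\ge0$. It also allows us to replace $\mathcal E$ by its right limit. We have $D(0)=0$, because the initial energies converge. On $\mathbb R^d$, testing the continuity equation with cutoffs of $1$ and $|x|^2$ shows that the mass is conserved and the second moment stays finite.

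**Step 3: making the defect small.** The function $\mathcal E$ is right-continuous and $E$ is lower semicontinuous. So $D$ is upper semicontinuous from the right. Hence

$$t_1=\inf\{t:D(t)>\delta e^{-t}\}$$

is positive, and $D(t_1)\ge\delta e^{-t_1}$ if $t_1$ is finite.

In that case, continue from time $t_1$ with a new solution that has data $(\rho_{t_1},J_{t_1})$ and zero initial defect. The concatenation is dissipative, and $\mathcal E$ drops by at least $\delta e^{-t_1}$ at time $t_1$. Repeat this procedure. Since $\mathcal E$ is bounded below, only finitely many restarts occur in any bounded interval. ∎

## 8. Capillarity

The paper [1] also treats the Euler–Korteweg system. For $d=1$ and $b=0$ it reads

$$\rho_t+J_x=0,\qquad \varepsilon^2J_t+J+\big(\varepsilon^2J^2/\rho+S(\rho)\big)_x=0,$$

where $S(\rho)=\rho^\gamma+\frac32\rho_x^2-(\rho\rho_x)_x$. In this section subscripts denote derivatives. The formal limit is the Cahn–Hilliard equation $\sigma_t=S(\sigma)_{xx}$.

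**Proposition 8.** *Let $(\rho^\varepsilon,J^\varepsilon)$ be distributional solutions on $(0,T)\times\mathbb T$, with $\rho^\varepsilon\geq0$ bounded in $L^\infty_tH^1_x$ and $\int_0^TV^2$ bounded. The mass need not be normalized.*

*(i) A subsequence of $\rho^\varepsilon$ converges uniformly to a solution $\sigma$ in the sense of Bernis and Friedman [21]. That is, $\sigma_t+\bar J_x=0$ for some $\bar J\in L^2$, with $\bar J=-S(\sigma)_x$ in the open set $\{\sigma>0\}$ and $\bar J=0$ a.e. elsewhere.*

*(ii) The equation $\sigma_t=S(\sigma)_{xx}$ can fail in distributions.*

*Proof.* (i) The fluxes are bounded in $L^2$. By the Aubin–Lions lemma, $\rho^\varepsilon\to\sigma$ uniformly and $J^\varepsilon\rightharpoonup\bar J$ along a subsequence. Since $\iint\bar J^2/\sigma<\infty$, we have $\bar J=0$ a.e. on $\{\sigma=0\}$.

Let $\Psi^\varepsilon$ be the mean-zero primitive of $\rho^\varepsilon-\sigma-\int(\rho^\varepsilon-\sigma)$. Then $\Psi^\varepsilon$ and $\Psi^\varepsilon_x$ tend to zero uniformly, and $\Psi^\varepsilon_t$ is bounded in $L^2$. Test the momentum equation with $\varphi(t)\Psi^\varepsilon$, where $0\le\varphi\in C_c^\infty(0,T)$. Every term other than the one containing $\Psi^\varepsilon_{xx}$ tends to zero. Hence

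$$\iint\varphi\,\rho^\varepsilon\rho^\varepsilon_x(\rho^\varepsilon-\sigma)_x\to0 .$$

By weak convergence, also $\iint\varphi\,\rho^\varepsilon\sigma_x(\rho^\varepsilon-\sigma)_x\to0$. Subtracting, we find that $\rho^\varepsilon_x\to\sigma_x$ in $L^2_{\rm loc}(\{\sigma>0\})$. So we may pass to the limit in the momentum equation on $\{\sigma>0\}$.

(ii) Let $U(s)=s^\gamma/(\gamma-1)$. For large $\mu$, solve

$$\phi''=U'(\phi)-\mu,\qquad \phi(0)=0,\qquad \phi'(0)=1 .$$

The first integral is $\phi'^2=1+2U(\phi)-2\mu\phi$. It shows that $\phi$ returns to zero after a length $L(\mu)$, which depends continuously on $\mu$ and tends to zero as $\mu\to\infty$. On this droplet $|\phi'|\le1$, and

$$S(\phi)=\phi^\gamma+\tfrac12\phi'^2-\phi\phi''=\tfrac12 .$$

The product $\phi\phi'$ vanishes at both ends. So any chain of such droplets filling the circle has $S\equiv\frac12$ in distributions. It is therefore a steady solution, with $J=0$, for every $\varepsilon$.

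Take one droplet of fixed length $L_0<1$, followed by $n$ droplets of length $(1-L_0)/n$, and put $\varepsilon=1/n$. The limit $\sigma$ is the single large droplet. It is steady, but $S(\sigma)=\frac12\,1_{\{\sigma>0\}}$, so $S(\sigma)_{xx}\ne0$. ∎
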